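\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,bbm,enumerate,mathrsfs}
\usepackage[parfill]{parskip}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\bfN}{\mathbf{N}}
\newcommand{\rA}{\mathrm{A}}
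\newcommand{\one}{\mathbbm{1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Kos}{\mathrm{Kos}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Soergel bimodules and the Hilbert scheme]{Triangulated 2-representations of Soergel bimodules via the Hilbert scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper describes the triangulated $2$-representations of Soergel bimodules of type $A$ in terms of the Hilbert scheme of points in the plane. We classify the thick tensor ideals of the homotopy category of Soergel bimodules. Its Balmer spectrum is the space of torus-stable subvarieties of the Lagrangian of subschemes supported on a line. Over the coinvariant algebra, the Lagrangian is replaced by the punctual Hilbert scheme. Further, we show that triangulated $2$-representations with apex $\lambda$ are the same as dg categories over a polynomial ring with one generator for each box of $\lambda$.
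\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The additive $2$-representation theory of Soergel bimodules has a finite and discrete answer. For the symmetric group $S_n$, Mazorchuk and Miemietz proved that every simple transitive $2$-representation is a cell $2$-representation, so there is one for each partition of $n$ \cite{MM}. For other finite Coxeter groups there are still only finitely many, and they are governed by fusion categories \cite{MMMTZ}.

Many applications need complexes, since the braid relations hold only in the homotopy category of Soergel bimodules \cite{Ro}. With such examples in mind, Laugwitz and Miemietz set up a theory of pretriangulated $2$-representations and described the cyclic ones by dg algebra $1$-morphisms \cite{LM1}, see also \cite{LM2}. They asked whether passing to complexes creates new simple $2$-representations \cite[Section~5.2]{LM1}. Their notion of simplicity concerns ideals of morphisms in a dg category, and is not invariant under quasi-equivalence. Up to quasi-equivalence, the basic problems are to describe the $2$-representations and to classify the tensor ideals which annihilate them. To our knowledge, both were open for Soergel bimodules of type $A$.

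The present paper treats both problems for $S_n$ over $\CC$. The answer is no longer discrete. Let $\cH$ be the bounded homotopy category of Soergel bimodules for $S_n$. Let $\Hilb$ be the Hilbert scheme of $n$ points in $\CC^2$, with its action of $T=(\CC^*)^2$, and let $L\subset\Hilb$ be the Lagrangian of subschemes supported on the $x$-axis. It is a disjoint union of affine spaces $C_\lambda$, one for each partition $\lambda$ of $n$. Write $|L|$ for the space of irreducible closed $T$-stable subvarieties of $L$. Our results are as follows.
\begin{itemize}
\item Thick tensor ideals of $\cH$ are in bijection with specialization-closed subsets of $|L|$, see Theorem~\ref{thm:thick}. Hence \emph{the Balmer spectrum of $\cH$ is homeomorphic to $|L|$}. Localizing tensor ideals of the ind-completion correspond to arbitrary subsets of $|L|$, see Theorem~\ref{thm:loc}.
\item Every triangulated $2$-representation of $\cH$ has a finite filtration in which each subquotient has an apex $\lambda$. In Corollary~\ref{cor:apex} we show that the $2$-representations with apex $\lambda$ are the same as the dg categories linear over
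\[
\CC[C_\lambda]=\CC[u_\square\mid \square\in\lambda].
\]
Here $u_\square$ has internal degree $2h(\square)$ and cohomological degree $-2l(\square)$, where $h$ and $l$ are the hook and leg lengths.
\item Every simple $2$-representation determines a point of $|L|$ through its annihilator, and every point occurs, see Corollary~\ref{cor:prime}.
\item For Soergel bimodules over the coinvariant algebra, $L$ is replaced by the punctual Hilbert scheme, see Theorem~\ref{thm:punctual}. Finitary $2$-representations see only its $T$-fixed points. Thus the homotopy-invariant form of the question in \cite{LM1} has a positive answer. For $n\geq4$ there are infinitely many new simple $2$-representations with distinct annihilators.
\end{itemize}

A close link between $\cH$ and Hilbert schemes was predicted by Gorsky, Negu\c{t} and Rasmussen \cite{GNR}. Oblomkov and Rozansky developed such a link using matrix factorizations \cite{OR}. Elias and Hogancamp constructed idempotent complexes for the cells of $S_n$ \cite{EH}. For $\lambda=(1^n)$, the polynomial ring above is the endomorphism ring of a categorified Young symmetrizer, computed by Hogancamp \cite{Ho}. For general projectors, a description by charts on flag Hilbert schemes is conjectured in \cite{GNR}. Our classification of ideals follows the pattern of Hopkins--Neeman and Thomason \cite{Ne,Th}, in the noncommutative version \cite{NVY} of Balmer's framework \cite{Ba}.

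We use two deep inputs. One is the computation of the categorical trace of $\cH$ by Gorsky--Hogancamp--Wedrich \cite{GHW} and Ho--Li \cite{HL}. The other is Haiman's work on the Procesi bundle \cite{Ha1,Ha2}. As in \cite{HL}, they combine to give a functor from $\cH$ to sheaves on $L$. This functor is neither monoidal nor fully faithful. Our main point is that it nevertheless determines all tensor ideals of $\cH$, and each cell subquotient up to Morita equivalence. The argument uses the smoothness of $\Hilb$, and we do not treat other Coxeter types.

In Section~\ref{sec:gen} we fix conventions, and in Section~\ref{sec:alg} we use an algebra $1$-morphism to reduce each apex to a monoidal category generated by its unit. Section~\ref{sec:hilb} collects the geometry, which Section~\ref{sec:trace} compares with the cell filtration of $\cH$. The main theorems are proved in Section~\ref{sec:main}. Section~\ref{sec:ex} treats the coinvariant algebra and gives examples.

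\section{Generalities}\label{sec:gen}

\subsection{Graded dg categories}

We work over $\CC$. All complexes carry an internal $\mathbb Z$-grading, and bidegrees are written as (internal, cohomological). A \textbf{shift} is any combination of internal and cohomological shifts. Let $\cV$ be the symmetric monoidal category of such complexes with finite-dimensional cohomology.

We consider graded dg categories up to quasi-equivalence and idempotent completion. That is, we regard them as idempotent complete $\cV$-linear stable $\infty$-categories, and use \cite{Lu} for monoidal structures and relative tensor products. Verdier quotients are idempotent completed. We write $\wh{\cC}$ for the ind-completion of $\cC$, and $\Hom(X,Y)$ for the bigraded space of homotopy classes of morphisms from $X$ to all shifts of $Y$. Thick and localizing subcategories are closed under all shifts, and $\Loc(-)$ is the localizing subcategory generated by a class of objects. For a graded dg algebra $A$, we write $D(A)$ for its derived category and $\Perf(A)$ for the compact objects.

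Let $\cC$ be rigid monoidal, with tensor product written as juxtaposition. All \textbf{ideals} are two-sided tensor ideals. By the triangle identities,
\begin{equation}\label{eq:zigzag}
X \text{ is a direct summand of } XX^*X .
\end{equation}
Hence, for thick ideals $\I$ and $\J$, the products $\I\J$ generate $\I\cap\J$. The localizing ideal $\wh{\I}=\Loc(\I)$ satisfies $\wh{\I}\cap\cC=\I$ \cite{Ne2}. By rigidity, the right orthogonal $\I^\perp\subseteq\wh{\cC}$ is also a localizing ideal. It is equivalent to the ind-completion of $\cC/\I$, and is annihilated by $\I$ on both sides. There is an exact triangle
\begin{equation}\label{eq:idem}
e_\I\to\one\to f_\I,\qquad e_\I\in\wh{\I},\quad f_\I\in\I^\perp .
\end{equation}

\subsection{Soergel bimodules}

Let $W=S_n$ act on $R=\CC[x_1,\dots,x_n]$, with $x_i$ in bidegree $(2,0)$. Let $\cS$ be the monoidal category of Soergel bimodules \cite{So}, with indecomposable objects $B_w$. Then $\cH=K^b(\cS)$ is rigid monoidal. The ring $R^W$ acts centrally, and the graded morphism spaces of $\cS$ are free of finite rank over it.

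\begin{lemma}\label{lem:compact}
Let $X\in\wh{\cH}$. If $\Hom(B_w,X)$ is finitely generated over $R^W$ for all $w$, then $X\in\cH$.
\end{lemma}

\begin{proof}
The category $\wh{\cH}$ is the derived category of the graded endomorphism algebra of $\bigoplus_wB_w$. This algebra is finite over $R^W$, and is non-negatively graded with semisimple degree zero part \cite{EW}. It therefore suffices to show that its simple modules $S_w$ have finite projective dimension.

Let $R_w$ be the standard bimodule and $\nabla_w=\bigoplus_u\Hom(B_u,R_w)$. By Soergel's hom formula \cite[Theorem~5.15]{So}, $\Hom(B_u,R_w)$ is free over $R$, vanishes unless $u\geq w$, and has rank one for $u=w$. By the same formula, $\Hom(B_u,-)$ is exact on the standard filtration of $B_w$. This filtration has a shift of $R_w$ at the top, and its other subquotients have smaller indices. By induction, $\nabla_w$ has finite projective dimension. By the Koszul resolution, so has $\nabla_w\otimes_R\CC$. Its composition factors are, up to shift, one copy of $S_w$ and some $S_u$ with $u>w$. Descending induction completes the proof.
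\end{proof}

For a partition $\lambda$ of $n$, let $W_\lambda$ be the Young subgroup and $w_\lambda$ its longest element. Every two-sided Kazhdan--Lusztig cell contains exactly one $w_\lambda$, and we call it \textbf{the cell $\lambda$}. For $w$ in the cell $\mu$, the bimodule $B_w$ is a summand of $XB_{w_\lambda}Y$ for some $X,Y\in\cS$ if and only if $\mu\geq\lambda$ in the dominance order, see \cite{Ge}.

A set $\Sigma$ of partitions is \textbf{saturated} if it is upward closed. The $B_w$ in the cells belonging to $\Sigma$ then generate a thick subcategory $\cH_\Sigma$, which is an ideal. We write $e_\Sigma\to\one\to f_\Sigma$ for its triangle \eqref{eq:idem}. In particular, we have ideals $\cH_{\geq\lambda}$ and $\cH_{>\lambda}$. In a maximal chain of saturated sets, consecutive members differ by one partition.

\subsection{Triangulated \texorpdfstring{$2$}{2}-representations}

\begin{definition}
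A \textbf{triangulated $2$-representation} of $\cH$ is a small idempotent complete stable module category $\bfM$ over $\cH$. It is \textbf{simple} if it is nonzero and has no proper nonzero thick subrepresentation. It \textbf{has apex $\lambda$} if it is annihilated by $\cH_{>\lambda}$ and is generated by $\cH_{\geq\lambda}\bfM$ as a thick subcategory.
\end{definition}

A pretriangulated $2$-representation of $\cS$ in the sense of \cite{LM1} defines a triangulated one, and quasi-equivalences become equivalences. We usually omit the word triangulated.

\begin{lemma}\label{lem:filtration}
Every $2$-representation $\bfM$ has a finite filtration by thick subrepresentations such that each Verdier subquotient has an apex. In particular, a simple $2$-representation has an apex.
\end{lemma}

\begin{proof}
Choose a maximal chain $(\Sigma_i)$ of saturated sets, and let $\bfM_i$ be generated by $\cH_{\Sigma_i}\bfM$. Let $\Sigma_i\setminus\Sigma_{i-1}=\{\lambda\}$. Then $\bfM_i/\bfM_{i-1}$ is annihilated by $\cH_{>\lambda}$. It is generated by the objects $B_wm$ with $w$ in the cell $\lambda$ and $m\in\bfM$. By \eqref{eq:zigzag}, $B_wm$ is a summand of $B_w(B_w^*B_wm)$, and $B_w^*B_wm\in\bfM_i$.
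\end{proof}

\section{Algebra \texorpdfstring{$1$}{1}-morphisms attached to cells}\label{sec:alg}

Throughout this section we fix a partition $\lambda$.

\subsection{The monoidal category \texorpdfstring{$\cD_\lambda$}{D}}\label{sec:D}

Put $R^\lambda=R^{W_\lambda}$. Let $\cS^\lambda$ be the monoidal category of singular Soergel $R^\lambda$-$R^\lambda$-bimodules \cite{Wi}, with unit $\one_\lambda$, and let $\cH^\lambda=K^b(\cS^\lambda)$. Consider the bimodules
\[
P={}_RR_{R^\lambda},\qquad Q={}_{R^\lambda}R_R .
\]
They are biadjoint up to shift, and $PQ$ is a shift of $B_{w_\lambda}$. Moreover, $QP$ is a direct sum of shifts of $\one_\lambda$, including $\one_\lambda$ itself.

Let $N\in\cS^\lambda$ be indecomposable and not a shift of $\one_\lambda$. By \cite{Wi}, $PNQ$ is a shift of $B_x$, where $x\neq w_\lambda$ is the longest element of a double coset of $W_\lambda$. Such an $x$ lies above $w_\lambda$ in both the left and the right preorder. If it were in the cell $\lambda$, it would be in the same left and right cells as $w_\lambda$, which the Robinson--Schensted correspondence rules out. So $x$ lies in a cell $\mu>\lambda$.

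Let $\cN\subseteq\cH^\lambda$ be the thick subcategory generated by these $N$. By the above,
\begin{equation}\label{eq:N}
P\cN Q\subseteq\cH_{>\lambda},\qquad Q\cH_{>\lambda}P\subseteq\cN .
\end{equation}
Since $NN'$ is a summand of $Q(PNQ)(PN'Q)P$, it follows that $\cN$ is an ideal.

\begin{definition}
We set $\cD_\lambda=\cH^\lambda/\cN$, and identify $\wh{\cD}_\lambda$ with $\cN^\perp$.
\end{definition}

The monoidal category $\cD_\lambda$ is generated by its unit as a thick subcategory. By \eqref{eq:N} and adjunction,
\begin{equation}\label{eq:Nperp}
P\wh{\cD}_\lambda Q\subseteq\wh{\cH}_{\geq\lambda}\cap\cH_{>\lambda}^\perp,\qquad Q\cH_{>\lambda}^\perp P\subseteq\wh{\cD}_\lambda .
\end{equation}

\subsection{Morita equivalence}

The nil-Hecke algebra $\rA=\End_{R^\lambda}(R)$ is an algebra $1$-morphism in $\cS$, isomorphic to a shift of $PQ$. The functor $N\mapsto PNQ$ is conservative and has a left adjoint. By monadicity it identifies $\cH^\lambda$ with the compact $\rA$-bimodules in $\wh{\cH}$.

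For a $2$-representation $\bfM$, let $\bfM^\lambda$ be the category of compact left $\rA$-modules in $\wh{\bfM}$. It is a module category over $\cH^\lambda$. Writing ${}_\rA\cH$ and $\cH_\rA$ for the compact left and right $\rA$-modules in $\wh{\cH}$, we have $\bfM^\lambda\simeq{}_\rA\cH\otimes_\cH\bfM$ \cite[Section~4.8.4]{Lu}. The bimodules $P$ and $Q$ act as the forgetful and free module functors, up to shift. The following is a derived form of the usual Morita theory of algebra $1$-morphisms, cf.\ \cite[Section~4]{LM1}.

\begin{proposition}\label{prop:morita}
The assignment $\bfM\mapsto\bfM^\lambda$ is an equivalence from $2$-representations with apex $\lambda$ to module categories over $\cD_\lambda$. For such $\bfM$ the following hold.
\begin{enumerate}[(a)]
\item An object $X\in\cH$ annihilates $\bfM$ if and only if $QYXY'P$ annihilates $\bfM^\lambda$ for all $Y,Y'\in\cH$.
\item Thick subrepresentations of $\bfM$ are in bijection with thick subcategories of $\bfM^\lambda$.
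\end{enumerate}
\end{proposition}

\begin{proof}
For an $\cH^\lambda$-module category $\bfN$, put $\mathrm{I}(\bfN)=\cH_\rA\otimes_{\cH^\lambda}\bfN$. Since ${}_\rA\cH\otimes_\cH\cH_\rA\simeq\cH^\lambda$, we have $\mathrm{I}(\bfN)^\lambda\simeq\bfN$. For any $\bfM$, the natural functor $\mathrm{I}(\bfM^\lambda)\to\bfM$ therefore induces an equivalence on $\rA$-modules. Its source is generated by the objects $YPm$ with $Y\in\cH$ and $m\in\bfM^\lambda$. Up to shift,
\[
\Hom(YPm,Y'Pm')\cong\Hom(m,QY^*Y'Pm')
\]
in both source and target. So this functor is fully faithful, and its image is the thick subcategory generated by $\cH_{\geq\lambda}\bfM$. Thus $\cH^\lambda$-module categories are equivalent to those $\bfM$ which are generated by $\cH_{\geq\lambda}\bfM$.

We prove (a) for all such $\bfM$. One direction is clear. For the other, $XYPm$ is a summand of a shift of $XYP(QY^*X^*XYP)m$, as in \eqref{eq:zigzag}. Now (a) and \eqref{eq:N} show that $\cH_{>\lambda}$ annihilates $\bfM$ if and only if $\cN$ annihilates $\bfM^\lambda$. This gives the equivalence.

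For (b), note that $f_{\geq\lambda}$ annihilates $\bfM$. So any $m\cong e_{\geq\lambda}m$ lies in $\Loc(\cH_{\geq\lambda}m)$, and hence in the thick subcategory generated by $\cH_{\geq\lambda}m$. A thick subrepresentation is therefore generated by its $\rA$-modules. Conversely, a thick subcategory $\bfN\subseteq\bfM^\lambda$ is stable under all $QYP$, because $\cD_\lambda$ is generated by its unit. So $\bfN$ is the category of $\rA$-modules in the subrepresentation generated by $P\bfN$.
\end{proof}

\section{The Hilbert scheme}\label{sec:hilb}

\subsection{The Lagrangian and its cells}

Let $\Hilb$ be the smooth variety of ideals $I\subset\CC[x,y]$ of codimension $n$. The torus $T$ scales $x$ and $y$. We convert $T$-weights into bidegrees by
\begin{equation}\label{eq:deg}
\deg x=(2,0),\qquad\deg y=(-2,2).
\end{equation}
The fixed points are the monomial ideals $I_\lambda$, where the monomials outside $I_\lambda$ are the $x^iy^j$ with $i<\lambda_{j+1}$. Let $U_\lambda$ be the set of $I$ for which these monomials form a basis of $\CC[x,y]/I$. The $U_\lambda$ form a $T$-stable affine open cover \cite{Ha1}.

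Let $L$ be the closed subset on which $y$ acts nilpotently on $\CC[x,y]/I$. It is the disjoint union of the sets
\[
C_\lambda=\{I\in L\mid \dim\CC[x,y]/(I,y^j)=\lambda_1+\dots+\lambda_j\text{ for all }j\}.
\]
These are the attracting cells of the $I_\lambda$ for the one-parameter subgroup $(s,s^{-1})$. By the formula for the tangent weights \cite{ES,Ha2}, $C_\lambda$ is an affine space of dimension $n$, with
\begin{equation}\label{eq:cell}
\CC[C_\lambda]=\CC[u_\square\mid\square\in\lambda],\qquad\deg u_\square=(2h(\square),-2l(\square)).
\end{equation}

A closed $T$-stable set which meets $C_\lambda$ contains $I_\lambda$. Hence $C_\lambda\subseteq U_\lambda$. For saturated $\Sigma$, the union $L_\Sigma=\bigcup_{\lambda\in\Sigma}C_\lambda$ is closed, by semicontinuity. For $I\in U_\lambda$, the ideal generated by $y^j$ in $\CC[x,y]/I$ has dimension at least $\sum_{i>j}\lambda_i$. So $U_\lambda$ meets $C_\mu$ only if $\mu\leq\lambda$, and
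\begin{equation}\label{eq:chart}
U_\lambda\cap L_{\geq\lambda}=C_\lambda .
\end{equation}

\subsection{The Procesi bundle}

Put $\Lambda=\CC[x_1,\dots,x_n,y_1,\dots,y_n]\rtimes W$. The \textbf{isospectral Hilbert scheme} $\mathsf X_n$ is the reduced fibre product of $\Hilb$ and $\CC^{2n}$ over $\CC^{2n}/W$. Let $\PP$ be the pushforward of its structure sheaf to $\Hilb$. We write $\lambda'$ for the transposed partition, and $V_\lambda$ for the irreducible $W$-module, with $V_{(n)}$ trivial.

\begin{theorem}[{\cite{Ha1,Ha2,BKR}}]\label{thm:haiman}
The following statements hold.
\begin{enumerate}[(a)]
\item The scheme $\mathsf X_n$ is Cohen--Macaulay, and $\PP$ is a vector bundle. Its invariant part is $\OO$, and its anti-invariant part is the determinant of the tautological bundle.
\item The bundle $\PP$ is a $T$-equivariant tilting generator with endomorphism ring $\Lambda$.
\item The quotient of the fibre of $\PP$ at $I_\lambda$ by $(y_1,\dots,y_n)$ is the permutation module on $W/W_{\lambda'}$.
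\end{enumerate}
\end{theorem}

Both line bundles in (a) are trivial on each $U_\lambda$, up to a character of $T$. Put
\[
\Delta=\PP/(y_1,\dots,y_n)\PP,\qquad\Delta_\lambda=\Hom_W(V_{\lambda'},\Delta).
\]
The next lemma is the geometric form of the triangularity of Macdonald polynomials, cf.\ \cite{Ha1,BF}.

\begin{lemma}\label{lem:delta}
The sequence $y_1,\dots,y_n$ is regular on $\PP$. The sheaf $\Delta_\lambda$ is supported on $L_{\geq\lambda}$, and its restriction to $U_\lambda$ is a shift of $\CC[C_\lambda]$.
\end{lemma}

\begin{proof}
The subscheme $\tilde L=\{y_1=\dots=y_n=0\}$ of $\mathsf X_n$ is finite over $L$, so it has dimension $n$. By Theorem~\ref{thm:haiman}(a), the sequence is regular and $\tilde L$ is Cohen--Macaulay.

We claim that $\tilde L$ is reduced. The disjoint unions of subschemes with ideals $(y^{\lambda'_i},x-g_i(y))$ form an $n$-dimensional, hence dense, subset of $C_\lambda$. Above such a point, $\mathsf X_n$ is locally the product of the $\mathsf X_{\lambda'_i}$. Above $U_{(1^m)}$, the scheme $\mathsf X_m$ is an affine space whose coordinates are $y_1,\dots,y_m$ and the coefficients of $g$, see \cite[Sections~3.3 and~3.6]{Ha1}. So $\tilde L$ is generically smooth. Being Cohen--Macaulay, it is reduced.

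By Theorem~\ref{thm:haiman}(c), the dimension of the fibre of $\Delta_\lambda$ at $I_\mu$ is the Kostka number $K_{\lambda'\mu'}$. It vanishes unless $\mu\geq\lambda$, which gives the statement on supports. By \eqref{eq:chart}, $\Delta_\lambda|_{U_\lambda}$ is supported on $C_\lambda$. It is a summand of the pushforward of $\OO_{\tilde L}$, and $\tilde L$ is reduced of pure dimension $n$. Hence it is a torsion-free $\CC[C_\lambda]$-module. As $K_{\lambda'\lambda'}=1$, it is nonzero and cyclic by the graded Nakayama lemma.
\end{proof}

\subsection{Supports}

The rule \eqref{eq:deg} involves only even cohomological degrees. It therefore defines a symmetric monoidal functor from the derived category $\mathrm{Rep}(T)$ of $T$-modules to $\wh{\cV}$. We set
\[
\cX=\mathrm{QCoh}^T(\Hilb)\otimes_{\mathrm{Rep}(T)}\wh{\cV},
\]
where $\mathrm{QCoh}^T$ is the equivariant derived category. On a $T$-stable affine open set $U$, this construction gives $D(\CC[U])$, where the bigraded ring $\CC[U]$ has zero differential. By Theorem~\ref{thm:haiman}(b), we have $\cX\simeq D(\Lambda)$.

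For a $T$-variety $Y$, let $|Y|$ be the set of its irreducible closed $T$-stable subvarieties. It is a noetherian space whose closed sets are the $|Y'|$ for closed $T$-stable $Y'\subseteq Y$. A subset is \textbf{specialization-closed} if it is a union of closed sets.

A point $p\in|U|$ is a homogeneous prime ideal of $\CC[U]$. Its \textbf{graded residue field} $\kappa(p)$ is obtained from $\CC[U]/p$ by inverting all nonzero homogeneous elements. We also view $\kappa(p)$ as an object of $\cX$, by pushforward. For $K\in\cX$ and $Z\subseteq|\Hilb|$, put
\[
\supp K=\{p\mid K\otimes\kappa(p)\neq0\},\qquad\cX_Z=\{K\mid\supp K\subseteq Z\}.
\]
We abbreviate $\cX_{|Y|}$ to $\cX_Y$.

\begin{lemma}\label{lem:supp}
Let $K\in\cX$ and $Z\subseteq|\Hilb|$.
\begin{enumerate}[(a)]
\item We have $\cX_Z=\Loc(\kappa(p)\mid p\in Z)$.
\item If $\supp K\subseteq|U_\lambda|$, then $K$ is pushed forward from $U_\lambda$, and $\Loc(K)=\cX_{\supp K}$.
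\item If $Z$ is closed, then $\cX_Z^\perp$ consists of the objects whose support misses $Z$. There is a triangle $K'\to K\to K''$ with $K'\in\cX_Z$ and $\supp K''=\supp K\setminus Z$.
\item Compact objects have closed support. Equivariant coherent sheaves give compact objects with their usual support.
\end{enumerate}
Likewise, $\Loc(N)=\Loc(\kappa(p)\mid p\in\supp N)$ for every $N\in D(\CC[C_\lambda])$.
\end{lemma}

\begin{proof}
We follow \cite{Ne}. Let $A$ be $\CC[U_\lambda]$ or $\CC[C_\lambda]$. We first show that $A$ lies in the localizing subcategory generated by all $\kappa(p)$. If not, choose a homogeneous ideal $\mathfrak a$ maximal such that $A/\mathfrak a$ does not lie in it. Then $\mathfrak a$ is prime. The cokernel of $A/\mathfrak a\to\kappa(\mathfrak a)$ is a union of finite extensions of shifts of modules $A/\mathfrak b$ with $\mathfrak b\supsetneq\mathfrak a$. This is a contradiction.

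By the \v{C}ech resolution, the same holds for the unit of $\cX$. So $K$ lies in the localizing subcategory generated by the objects $K\otimes\kappa(p)$. Each of these is a direct sum of shifts of $\kappa(p)$, and $\kappa(p)\otimes\kappa(q)=0$ for $p\neq q$. This gives (a) and the first part of (b). Since $A$ generates $D(A)$, every localizing subcategory of $D(A)$ is closed under tensoring with $\kappa(p)$. This gives the rest of (b) and the final statement.

For (c), let $j$ be the inclusion of the open complement of $Z$. Then $\cX_Z$ is the kernel of $j^*$, and we take $K''=j_*j^*K$. For (d), a perfect dg $A$-module has finitely generated cohomology, and its support is that of its cohomology. Coherent sheaves are perfect because $\Hilb$ is smooth.
\end{proof}

\section{The trace functor}\label{sec:trace}

\subsection{The derived horizontal trace}

Let $\tr\colon\cH\to\Tr(\cH)$ be the idempotent complete derived horizontal trace \cite{GHW,HL}. It comes with isomorphisms $\tr(XY)\cong\tr(YX)$, and its morphism complexes are derived coends
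\begin{equation}\label{eq:coend}
\RHom(\tr X,\tr Y)\simeq\int^{Z\in\cS}\RHom(X,ZYZ^*).
\end{equation}
The category $\Tr(\cH)$ and the functor $\tr$ are linear over $R^W$.

The same construction applies to the $2$-category of singular Soergel bimodules, where $Z$ runs over the $1$-morphisms with the appropriate source and target. This does not change $\Tr(\cH)$, because for $N\in\cH^\lambda$,
\begin{equation}\label{eq:summand}
\tr N\text{ is a direct summand of }\tr(NQP)\cong\tr(PNQ).
\end{equation}

\begin{theorem}[{\cite{GHW,HL,GW}}]\label{thm:trace}
The following statements hold.
\begin{enumerate}[(a)]
\item The object $\tr\one$ generates $\Tr(\cH)$ as a thick subcategory. Its dg endomorphism algebra is quasi-isomorphic to
\[
\Xi=\CC[x_1,\dots,x_n,\theta_1,\dots,\theta_n]\rtimes W
\]
with zero differential. Here $x_i$ is the trace of $x_i\in\End(\one)$, and the $\theta_i$ are exterior variables of bidegree $(2,-1)$.
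\item After twisting this identification by the sign character if necessary, $\tr\one_\lambda$ is, for every $\lambda$, a shift of the $W_\lambda$-anti-invariant summand of $\tr\one$.
\end{enumerate}
\end{theorem}

The formality in (a) is due to Ho and Li. In the language of annular webs, (b) says that an essential circle of thickness $k$ is the $k$-th exterior power of the circle of thickness one \cite{GW}. In the geometric model of \cite{HL}, it is the usual description of parabolic Grothendieck--Springer sheaves.

The Koszul resolution shows that the dg endomorphism algebra of the $\Lambda$-module $\Lambda/(y_1,\dots,y_n)$ is also $\Xi$. By Lemma~\ref{lem:delta}, this module corresponds to $\Delta$ under $D(\Lambda)\simeq\cX$. So $\Tr(\cH)$ is equivalent to the thick subcategory of $\cX$ generated by $\Delta$, as in \cite{HL}. We obtain functors
\[
\Phi\colon\wh{\cH}\to\cX,\qquad\Phi\colon\wh{\cH}^\lambda\to\cX,
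\]
which preserve colimits and compact objects, and satisfy $\Phi(XY)\cong\Phi(YX)$ and $\Phi(\one)=\Delta$. By Theorem~\ref{thm:trace}(b) and Young's rule, up to shift,
\begin{equation}\label{eq:unit}
\Phi(\one_\lambda)\cong\Delta_\lambda\oplus\bigoplus_{\mu>\lambda}\Delta_\mu^{\oplus K_{\mu\lambda}} .
\end{equation}
Let $\Psi\colon\cX\to\wh{\cH}$ be the right adjoint of $\Phi$. It also preserves colimits.

\begin{proposition}\label{prop:phi}
The functors $\Phi$ and $\Psi$ have the following properties.
\begin{enumerate}[(a)]
\item For $Y\in\wh{\cH}$, the object $\Psi\Phi(Y)$ lies in the localizing ideal generated by $Y$.
\item The functor $\Psi$ is conservative on $\Loc(\Delta)$, and sends its compact objects to $\cH$.
\item For one of the two line bundles $\mathcal E$ in Theorem~\ref{thm:haiman}(a), there are isomorphisms
\[
\Hom(\one_\lambda,N)\cong\Hom(\mathcal E,\Phi N),
\]
natural in $N\in\wh{\cH}^\lambda$, up to a shift depending only on $\lambda$.
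\end{enumerate}
\end{proposition}

\begin{proof}
(a) By \eqref{eq:coend} and continuity, $\Psi\Phi(Y)$ is the derived coend of the objects $ZYZ^*$.

(b) Conservativity holds because $\Delta$ lies in the image of $\Phi$. A compact object $K$ of $\Loc(\Delta)$ lies in $\Tr(\cH)$. All morphism spaces in $\Tr(\cH)$ are finitely generated over $R^W$, since $\Xi$ is. So $\Hom(B_w,\Psi K)=\Hom(\tr B_w,K)$ is finitely generated, and Lemma~\ref{lem:compact} applies.

(c) Each $R^\lambda$ is a commutative Frobenius algebra over $R^W$. So both adjoints of a singular Soergel bimodule are canonically its $R^W$-linear dual, up to shift. In other words, singular Soergel bimodules form a pivotal $2$-category, up to shifts. This gives coherent isomorphisms $\Hom(\one,XY)\cong\Hom(\one,YX)$, once each functor $\Hom(\one_\lambda,-)$ is suitably shifted. These functors therefore factor through the ordinary horizontal trace.

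For bimodules $X$ and $Y$, the complex \eqref{eq:coend} lies in non-positive cohomological degrees, and its $H^0$ is the morphism space of the ordinary horizontal trace. We thus get an exact functor $\Gamma\colon\Tr(\cH)\to\wh{\cV}$ such that $\Gamma\circ\tr$ is a shift of $\RHom(\one_\lambda,-)$ on each $\cH^\lambda$.

By Theorem~\ref{thm:trace}(a), $\Gamma$ is determined by the dg $\Xi$-module $\Gamma(\tr\one)$. Its cohomology is $R$, in cohomological degree zero. Since $\Xi$ lies in non-positive degrees, this dg module is determined by the action of $H^0(\Xi)=R\rtimes W$ on $R$. As the $x_i$ act by multiplication, that action is determined by the character $\epsilon$ by which $W$ acts on $1\in R$. Let $\mathcal E$ be the $\epsilon$-isotypic part of $\PP$. Then $\RHom(\mathcal E,\Delta)\cong R\otimes\epsilon$ is the same module. Hence $\Gamma\cong\RHom(\mathcal E,-)$ on $\Tr(\cH)$, and (c) follows by continuity.
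\end{proof}

\subsection{Kazhdan--Lusztig cells and attracting cells}

\begin{proposition}\label{prop:cells}
Let $\Sigma$ be saturated.
\begin{enumerate}[(a)]
\item For $w$ in the cell $\lambda$, the object $\Phi(B_w)$ is a summand of a finite sum of shifts of sheaves $\Delta_\mu$ with $\mu\geq\lambda$.
\item We have $\Loc(\Phi\cH_\Sigma)=\cX_{L_\Sigma}$. In particular, $\Loc(\Delta)=\cX_L$.
\item If $Y\in\cH_\Sigma^\perp$, then $\supp\Phi(Y)$ misses $|L_\Sigma|$.
\item If $N\in\wh{\cD}_\lambda$, then $\supp\Phi(N)\subseteq|C_\lambda|$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The bimodule $B_w$ is a summand of some $XPQY$ with $X,Y\in\cS$. So $\Phi(B_w)$ is a summand of $\Phi(QYXP)$. Let $N$ be an indecomposable summand of $QYXP$. If $N$ is a shift of $\one_\lambda$, we use \eqref{eq:unit}. Otherwise, by \eqref{eq:summand} and Section~\ref{sec:D}, $\Phi(N)$ is a summand of a shift of $\Phi(B_x)$, with $x$ in a cell $\mu>\lambda$. The claim follows by descending induction.

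(b) By (a), \eqref{eq:summand} and \eqref{eq:unit}, we have $\Loc(\Phi\cH_\Sigma)=\Loc(\Delta_\mu\mid\mu\in\Sigma)$. This is contained in $\cX_{L_\Sigma}$ by Lemma~\ref{lem:delta}. For the converse, let $\lambda$ be minimal in $\Sigma$, and put $\Sigma'=\Sigma\setminus\{\lambda\}$. By induction, $\Loc(\Phi\cH_\Sigma)$ contains $\cX_{L_{\Sigma'}}$. Apply Lemma~\ref{lem:supp}(c) to $K=\Delta_\lambda$ and $Z=|L_{\Sigma'}|$. Then $K''\in\Loc(\Phi\cH_\Sigma)$, and $\supp K''=|C_\lambda|$ by Lemma~\ref{lem:delta}. By Lemma~\ref{lem:supp}(b), $K''$ generates $\cX_{C_\lambda}$. Now use Lemma~\ref{lem:supp}(a).

(c) By Proposition~\ref{prop:phi}(a), $\Psi\Phi(Y)\in\cH_\Sigma^\perp$. By adjunction and (b), $\Phi(Y)\in\cX_{L_\Sigma}^\perp$.

(d) This follows from (b), (c), \eqref{eq:Nperp} and \eqref{eq:summand}.
\end{proof}

\begin{definition}
The \textbf{support} of $X\in\wh{\cH}$ is
\[
\supp X=\bigcup_{w\in W}\supp\Phi(XB_w)\subseteq|L| .
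\]
For $Z\subseteq|L|$, let $\I_Z=\{X\in\wh{\cH}\mid\supp X\subseteq Z\}$.
\end{definition}

Since $\Phi(YXY')\cong\Phi(XY'Y)$, each $\I_Z$ is a localizing ideal. Objects of $\cH$ have closed support. For $w$ in the cell $\lambda$, Proposition~\ref{prop:cells}(b) gives $\supp B_w=|L_{\geq\lambda}|$.

\section{Classification results}\label{sec:main}

\subsection{\texorpdfstring{$2$}{2}-representations with a given apex}

We need the following formality statement. The argument by even cells is known in homotopy theory, and goes back to Lurie \cite{Lu2}.

\begin{lemma}\label{lem:formal}
Let $E$ be an $E_2$-algebra in $\wh{\cV}$. Suppose that $H^*(E)$ is a polynomial ring $S$ on finitely many generators, of positive internal degree and of even non-positive cohomological degree. Then there is an equivalence of $E_2$-algebras $S\to E$ inducing the identity on cohomology.
\end{lemma}

\begin{proof}
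Write $S=\mathrm{Sym}(U)$, and give it an auxiliary grading by polynomial degree. As an augmented $E_2$-algebra, $S$ has a minimal cell decomposition. Its cells correspond to a basis of the reduced homology of the twofold bar construction, with dimensions lowered by two \cite[Sections~11 and~13]{GKR}. The twofold bar construction of $S$ is $\mathrm{Sym}(U[2])$. So all cells have even dimension, and those of polynomial degree one form a basis of $U$.

Map the cells of polynomial degree one to the given classes in $H^*(E)$. The obstruction to extending over any further cell is a class of odd cohomological degree in $H^*(E)$, and so vanishes. The resulting map $S\to E$ induces a ring homomorphism on cohomology which is the identity on $U$.
\end{proof}

\begin{theorem}\label{thm:local}
There is a monoidal equivalence $\cD_\lambda\simeq\Perf(\CC[C_\lambda])$. Under this equivalence, every $N\in\wh{\cD}_\lambda$ satisfies
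\[
\supp(PNQ)=\supp\Phi(N)=\supp N\subseteq|C_\lambda| .
\]
\end{theorem}

\begin{proof}
Let $\mathbf 1$ be the unit of $\wh{\cD}_\lambda=\cN^\perp$, and let $E$ be its endomorphism $E_2$-algebra. Since $\mathbf 1$ generates $\cD_\lambda$, there is a monoidal equivalence $\cD_\lambda\simeq\Perf(E)$ \cite[Sections~4.8.5 and~7.1.2]{Lu}. The ring $H^*(E)$ is graded commutative.

Put $A=\CC[U_\lambda]$, and let $N\in\wh{\cD}_\lambda$. By Proposition~\ref{prop:cells}(d) and Lemma~\ref{lem:supp}(b), $\Phi(N)$ is pushed forward from $U_\lambda$, where $\mathcal E$ is trivial. So Proposition~\ref{prop:phi}(c) gives natural isomorphisms
\begin{equation}\label{eq:yoneda}
\Hom(\mathbf 1,N)\cong\Hom(\one_\lambda,N)\cong H^*\big(\Phi(N)|_{U_\lambda}\big),
\end{equation}
up to a fixed shift. The right-hand side is naturally an $A$-module. By the Yoneda lemma, the resulting action of $A$ on the functor $\Hom(\mathbf 1,-)$ comes from a homomorphism of bigraded rings $\rho\colon A\to H^*(E)$.

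The fibre of $\one_\lambda\to\mathbf 1$ lies in $\wh{\cN}$. By \eqref{eq:N}, \eqref{eq:summand} and Proposition~\ref{prop:cells}(b), its image under $\Phi$ is supported on $L_{>\lambda}$, and so vanishes on $U_\lambda$. By \eqref{eq:unit} and Lemma~\ref{lem:delta}, up to shift,
\[
\Phi(\mathbf 1)|_{U_\lambda}\cong\Phi(\one_\lambda)|_{U_\lambda}\cong\Delta_\lambda|_{U_\lambda}\cong\CC[C_\lambda].
\]
Taking $N=\mathbf 1$ in \eqref{eq:yoneda}, we see that $H^*(E)$ is a shift of $\CC[C_\lambda]$ as an $A$-module. Let $g$ be a homogeneous generator. As $1\in\rho(A)g$, the element $g$ is invertible. Hence $H^*(E)=H^*(E)g^{-1}=\rho(A)$. The kernel of $\rho$ is the annihilator of this module, which is the ideal of $C_\lambda$. So $\rho$ induces an isomorphism $\CC[C_\lambda]\cong H^*(E)$. By \eqref{eq:cell} and Lemma~\ref{lem:formal}, it lifts to an equivalence of $E_2$-algebras. This proves the first claim.

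For $p\in|C_\lambda|$, consider $\kappa(p)\in\wh{\cD}_\lambda$. By \eqref{eq:yoneda}, the cohomology of $\Phi(\kappa(p))|_{U_\lambda}$ is a shift of $\kappa(p)$ as an $A$-module. So $\supp\Phi(\kappa(p))=\{p\}$. The last part of Lemma~\ref{lem:supp} now gives $\supp\Phi(N)=\supp N$ for all $N$. Finally, $\Phi(PNQB_w)\cong\Phi(NQB_wP)$. The object $NQB_wP$ is a direct sum of shifts of $N$, and has $N$ as a summand when $B_w=\one$. Hence $\supp(PNQ)=\supp N$.
\end{proof}

Combining this with Proposition~\ref{prop:morita}, we obtain the classification of the subquotients in Lemma~\ref{lem:filtration}.

\begin{corollary}\label{cor:apex}
Triangulated $2$-representations of $\cH$ with apex $\lambda$ are equivalent to module categories over $\Perf(\CC[u_\square\mid\square\in\lambda])$, where $u_\square$ has bidegree $(2h(\square),-2l(\square))$. A $2$-representation is simple if and only if the corresponding category is nonzero and has no proper nonzero thick subcategory.
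\end{corollary}

In particular, for $p\in|C_\lambda|$ the category $\Perf(\kappa(p))$ gives a simple $2$-representation with apex $\lambda$. We denote it by $\bfM(p)$.

\subsection{Localizing ideals}

\begin{theorem}\label{thm:loc}
The map $Z\mapsto\I_Z$ is a bijection from subsets of $|L|$ to localizing ideals of $\wh{\cH}$. The localizing ideal generated by $X$ is $\I_{\supp X}$. Moreover, $\Loc(\Phi\I_Z)=\cX_Z$, and
\begin{equation}\label{eq:suppcell}
\supp X\cap|C_\lambda|=\bigcup_{Y,Y'\in\cH}\supp(QYXY'P),
\end{equation}
where the supports on the right are those of the images in $\wh{\cD}_\lambda$.
\end{theorem}

\begin{proof}
For $p\in|C_\lambda|$, put $G_p=P\kappa(p)Q\in\wh{\cH}$. By Theorem~\ref{thm:local}, $\supp G_p=\{p\}$. We claim that every $X\in\wh{\cH}$ generates the same localizing ideal as a family $\{G_p\mid p\in Z\}$. Since every $\I_{Z'}$ is a localizing ideal, this forces $Z=\supp X$. The first two statements then follow.

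Choose a maximal chain $(\Sigma_i)$ of saturated sets. If $\Sigma_i\setminus\Sigma_{i-1}=\{\lambda\}$, put
\[
X_\lambda=f_{\Sigma_{i-1}}e_{\Sigma_i}X\in\wh{\cH}_{\Sigma_i}\cap\cH_{\Sigma_{i-1}}^\perp .
\]
Then $X$ is an iterated extension of the $X_\lambda$, so it generates the same ideal as they do.

We have $X_\lambda\cong e_{\Sigma_i}X_\lambda e_{\Sigma_i}$. The object $e_{\Sigma_i}$ lies in the localizing subcategory generated by $\cH_{\Sigma_{i-1}}$ and the objects $Y'PQY$. Moreover, $\cH_{\Sigma_{i-1}}$ annihilates the ideal generated by $X_\lambda$. Hence $X_\lambda$ generates the same ideal as the objects $PNQ$, where
\[
N=QYX_\lambda Y'P,\qquad Y,Y'\in\cH .
\]
These $N$ lie in $\wh{\cD}_\lambda$ by \eqref{eq:Nperp}. By Lemma~\ref{lem:supp}, $PNQ$ generates the same localizing subcategory as the $G_p$ with $p\in\supp N$. This proves the claim.

For \eqref{eq:suppcell}, choose the chain so that $\Sigma_{i-1}=\{\mu>\lambda\}$ and $\Sigma_i=\{\mu\geq\lambda\}$. Then $Q$ annihilates $\cH_{\Sigma_i}^\perp$, so $N\cong QYf_{\Sigma_{i-1}}XY'P$. By \eqref{eq:N}, this is the image of $QYXY'P$ in $\wh{\cD}_\lambda$.

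Finally, $\Phi\I_Z\subseteq\cX_Z$ by definition. For $p\in Z$, the object $\Phi(G_p)$ has support $\{p\}$. So $\Phi\I_Z$ generates $\cX_Z$, by Lemma~\ref{lem:supp}(a) and (b).
\end{proof}

\subsection{Thick ideals and the spectrum}

It remains to see that $\cH$ also remembers how the cells $C_\lambda$ are glued together.

\begin{theorem}\label{thm:thick}
Every closed subset of $|L|$ is the support of an object of $\cH$. The map
\[
Z\longmapsto\{X\in\cH\mid\supp X\subseteq Z\}
\]
is an isomorphism from the lattice of specialization-closed subsets of $|L|$ to the lattice of thick ideals of $\cH$.
\end{theorem}

\begin{proof}
Let $Z$ be closed, and let $K$ be the structure sheaf of the corresponding subvariety of $L$. It is a compact object of $\cX_L=\Loc(\Delta)$. By Proposition~\ref{prop:phi}(b), $X=\Psi K$ lies in $\cH$. We show that the closed set $S=\supp X$ equals $Z$.

By Theorem~\ref{thm:loc} and Proposition~\ref{prop:phi}(a), for every $Z'\subseteq|L|$ we have
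\begin{equation}\label{eq:local}
\Psi(\cX_{Z'})=\Psi(\Loc(\Phi\I_{Z'}))\subseteq\I_{Z'} .
\end{equation}
In particular, $S\subseteq Z$. Take the triangle $K'\to K\to K''$ with $K'\in\cX_S$ and $K''\in\cX_S^\perp$. We have $\Psi K\in\I_S$ by definition, and $\Psi K'\in\I_S$ by \eqref{eq:local}. Hence $\Psi K''\in\I_S$. But $\Psi K''$ is right orthogonal to $\I_S$ by adjunction, so it is zero. As $\Psi$ is conservative on $\cX_L$, we get $K''=0$. Thus $Z\subseteq S$.

Now let $\I$ be a thick ideal, and let $Z$ be the union of the supports of its objects. Then $Z$ is specialization-closed. By Theorem~\ref{thm:loc}, $\wh{\I}=\I_Z$, and so $\I=\I_Z\cap\cH$. Conversely, by the first statement, a specialization-closed set $Z$ is the union of the supports of the objects of $\I_Z\cap\cH$.
\end{proof}

A proper thick ideal $\mathfrak P$ is \textbf{prime} if $\I\J\subseteq\mathfrak P$ implies $\I\subseteq\mathfrak P$ or $\J\subseteq\mathfrak P$, for all thick ideals $\I$ and $\J$. The \textbf{Balmer spectrum} is the set of prime ideals, with basic closed sets $\{\mathfrak P\mid X\notin\mathfrak P\}$ \cite{Ba,NVY}.

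\begin{corollary}\label{cor:prime}
The map $p\mapsto\mathfrak P_p=\{X\in\cH\mid p\notin\supp X\}$ is a homeomorphism from $|L|$ to the Balmer spectrum of $\cH$. The prime ideals are exactly the annihilators of simple $2$-representations, and $\mathfrak P_p$ is the annihilator of $\bfM(p)$.
\end{corollary}

\begin{proof}
Recall that $\I\J$ generates $\I\cap\J$. So the ideal attached to $Z\neq|L|$ is prime if and only if any two points outside $Z$ have a common specialization outside $Z$. As $|L|$ is noetherian, this means that the complement of $Z$ is the set of generalizations of one point $p$. The ideal is then $\mathfrak P_p$. The basic closed sets correspond to the supports of objects, which are exactly the closed subsets of $|L|$.

If $\bfM$ is simple and $\J\bfM\neq0$, then $\J\bfM$ generates $\bfM$. So the annihilator of $\bfM$ is prime. The annihilator of $\bfM(p)$ is $\mathfrak P_p$ by Proposition~\ref{prop:morita}(a) and \eqref{eq:suppcell}.
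\end{proof}

\section{Applications and examples}\label{sec:ex}

\subsection{Soergel bimodules over the coinvariant algebra}

Let $\cS_0$ be the category of Soergel bimodules over the coinvariant algebra. Its morphism spaces are obtained from those of $\cS$ by applying $-\otimes_{R^W}\CC$. This is the graded finitary $2$-category studied in \cite{MMMTZ} and \cite[Section~5.5]{LM1}. Put $\cH_0=K^b(\cS_0)$. Let $\Hilb_0\subset L$ be the \textbf{punctual Hilbert scheme} of subschemes supported at the origin.

\begin{theorem}\label{thm:punctual}
Thick ideals of $\cH_0$ are in bijection with specialization-closed subsets of $|\Hilb_0|$. The Balmer spectrum of $\cH_0$ is homeomorphic to $|\Hilb_0|$, and every prime ideal is the annihilator of a simple $2$-representation.
\end{theorem}

\begin{proof}
Let $g_1,\dots,g_n$ be the elementary symmetric polynomials, viewed as endomorphisms of $\one$. Let $\Kos\in\cH$ be the product of the central objects $\cone(g_i)$. By Proposition~\ref{prop:cells}(a), each $\Phi(B_w)$ is a summand of a sum of shifts of $\Delta$. So $g_i$ acts on it as the function $g_i(x_1,\dots,x_n)$ on $\Hilb$, and $\supp\cone(g_i)$ is the zero locus of this function in $|L|$. The ideal generated by $\Kos$ is the intersection of those generated by the $\cone(g_i)$. Hence $\supp\Kos=|\Hilb_0|$.

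Since morphism spaces in $\cS$ are free over $R^W$, the monoidal functor $\pi\colon\cH\to\cH_0$ is derived base change along $R^W\to\CC$. Its image generates $\cH_0$. Its right adjoint $\pi_*$ is conservative, is $\cH$-linear on both sides, and satisfies $\pi_*\pi X\cong\Kos\cdot X$. In particular, $\pi_*$ preserves compact objects. For a thick ideal $\I$ of $\cH$, the objects $\pi_*\pi X$ with $X\in\I$ generate the intersection of $\I$ with the ideal generated by $\Kos$.

Let $M\in\cH_0$. The object $\pi\pi_*M$ is a finite extension of shifts of $M$, because $\CC\otimes^{\mathbb L}_{R^W}\CC$ is a finite-dimensional exterior algebra. Conversely, the bar resolution of $M$ by the objects $(\pi\pi_*)^kM$ shows that $M\in\Loc(\pi\pi_*M)$. As $M$ is compact, $M$ and $\pi\pi_*M$ generate the same thick subcategory. So $\pi$ and $\pi_*$ identify thick ideals of $\cH_0$ with thick ideals of $\cH$ supported in $|\Hilb_0|$, and they match the principal ones. The classification and the homeomorphism now follow as in Theorem~\ref{thm:thick} and Corollary~\ref{cor:prime}.

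Let $\mathfrak P$ be the prime ideal of $\cH_0$ at $p$. Choose $X\in\cH_0$ generating the ideal attached to the closure of $p$. Then $X\notin\mathfrak P$, and every thick ideal strictly containing $\mathfrak P$ contains $X$. By Zorn's lemma, the subrepresentation of $\cH_0/\mathfrak P$ generated by $X$ has a simple Verdier quotient. By \eqref{eq:zigzag}, $X$ does not annihilate this quotient. So its annihilator is $\mathfrak P$.
\end{proof}

\begin{corollary}
Let $\bfM$ be a simple $2$-representation of $\cH$ or $\cH_0$, and suppose that its point $p$ is not a $T$-fixed point. Then $\bfM$ is not the bounded homotopy category of a graded finitary $2$-representation. For $\cH_0$, such $\bfM$ exist when $n\geq2$, and they have infinitely many different annihilators when $n\geq4$.
\end{corollary}

\begin{proof}
View $\bfM$ as a $2$-representation of $\cH$, with annihilator $\mathfrak P_p$. Let $p\in|C_\lambda|$, so that $\bfM$ has apex $\lambda$. Some $u=u_\square$ does not vanish on $p$. Choose $N\in\cH^\lambda$ with image $\cone(u)\oplus\cone(u)[1]$ in $\cD_\lambda$. By \eqref{eq:suppcell}, $PNQ\in\mathfrak P_p$. Hence $u$ acts invertibly on $\bfM^\lambda$, and $\bfM$ has infinite-dimensional bigraded morphism spaces. This is impossible for bounded complexes over a graded finitary category. The last statement holds because $\Hilb_0$ has dimension $n-1$, while $T$-orbits have dimension at most two.
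\end{proof}

\subsection{Small ranks}

\begin{example}
Let $n=2$, so that the coinvariant algebra is $\CC[x]/(x^2)$ and $\Hilb_0=\mathbb P^1$. The space $|\Hilb_0|$ has two closed points and one generic point. So $\cH_0$ has five thick ideals. The minimal ideal at $I_{(2)}$ is generated by $B_s$. The one at $I_{(1,1)}$ is generated by the exact complex of bimodules
\[
\one(-2)\to B_s(-1)\to B_s(1)\to\one(2),
\]
which is nonzero in $\cH_0$ and annihilates $B_s$. Both objects act by zero on the stable category of graded $\CC[x]/(x^2)$-modules. This stable category is therefore a simple $2$-representation belonging to the generic point of $\mathbb P^1$.
\end{example}

\begin{example}
Let $n=3$. The generators of the polynomial rings in Corollary~\ref{cor:apex} have the following bidegrees.
\[
\begin{array}{c|ccc}
\lambda=(3)&(2,0)&(4,0)&(6,0)\\
\lambda=(2,1)&(2,0)&(2,0)&(6,-2)\\
\lambda=(1,1,1)&(2,0)&(4,-2)&(6,-4)
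\end{array}
\]
The first ring is $R^W$, and the last is the one computed in \cite{Ho}. The generators of nonzero cohomological degree have no counterpart in the additive theory.
\end{example}

\end{document}
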